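\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\gd}{\delta}
\newcommand{\gb}{\beta}
\newcommand{\vep}{\varepsilon}
\newcommand{\bk}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
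\newcommand{\SO}{\operatorname{SO}}

\begin{document}

\title[The Squarefree Sieve in Circle Packings]{The Squarefree Sieve in Apollonian and Kleinian Circle Packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, with a power saving error term, for the number of circles of squarefree curvature at most $T$ in any bounded primitive integral Apollonian packing. The proportion of such circles tends to an explicit Euler product, about $0.794$ or $0.397$ according to the class of the packing modulo $4$. We also count tangent pairs, triples and quadruples with squarefree curvatures, and we show that the predicted density holds in every bounded integral Kleinian packing whose limit set has dimension $\gd>6/5$. The spectral gap controls divisibility by $p^2$ only for $p$ below a small power of $T$. The main new estimate removes all larger primes, up to $T^{1/2}$. It comes from an incidence bound on the light cone and makes no use of expansion.
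\end{abstract}

\subjclass[2020]{Primary: 11N36, 52C26; Secondary: 11F72, 30F40}
\keywords{Squarefree Sieve, Thin Groups, Apollonian Packings, Spectral Gap}
\maketitle
\tableofcontents

\section{Introduction}

Sieves on the orbits of thin groups are well suited to producing upper bounds for primes and lower bounds for almost-primes. Asymptotic formulae are much harder to obtain, since they require some control of divisors which are too large for the orbit to be equidistributed. The first problem of this kind is to count squarefree values, and the best known thin orbit is the set of curvatures in an integral Apollonian circle packing \cite{GLMWY}. Counted with multiplicity, these curvatures satisfy the following.

\begin{theorem}[\cite{KO,LO,Vin}]\label{known}
Let $\cP$ be a bounded integral Apollonian packing, and let $N(T)$ be the number of its circles with curvature at most $T$ in absolute value. There are $c_\cP>0$ and $\eta_0>0$ such that
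\begin{equation}\label{NT}
N(T)=c_\cP T^\gd+O(T^{\gd-\eta_0}),
\end{equation}
where $\gd=1.3056\dots$ is the dimension of the residual set. At most $O(T^\gd/\log T)$ of these circles have prime curvature.
\end{theorem}

Fuchs and Sanden \cite{FS} used local densities to conjecture asymptotics for the number of circles, and of tangent pairs of circles, with prime curvatures. In this paper we settle the corresponding problem for squarefree curvatures. As far as we are aware, it was not known for any packing that a positive proportion of the circles have squarefree curvature.

One has to sift out the multiples of $p^2$ for all $p\le T^{1/2}$. We do so in three ranges:
\begin{enumerate}
\item for $p$ below a small power of $T$, by counting uniformly in congruence subgroups;
\item for $p<T^{\gd/3-\vep}$, by an incidence bound modulo $p^2$; and
\item for $p>T^{1-\gd/2+\vep}$, by showing that curvatures do not concentrate on any set of fewer than $T^{\gd/2-\vep}$ integers.
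\end{enumerate}
The last two ranges overlap exactly when $\gd>6/5$. For Apollonian packings Boyd \cite{Boyd} proved that $\gd>1.3$.

The argument applies to a wider class of packings, which we now describe. A \emph{packing} $\cP$ is an infinite family of circles bounding pairwise disjoint open discs in the Riemann sphere. It is \emph{Kleinian} if a geometrically finite group $\G\subset\operatorname{PSL}_2(\C)$ permutes the discs with finitely many orbits, and the limit set $\Lambda$ of $\G$ is the complement of their union. We write $\gd$ for the Hausdorff dimension of $\Lambda$. The packing is \emph{bounded} if one of the discs contains $\infty$. The curvature $b(C)$ is then the reciprocal of the radius of $C$, taken with a minus sign for the outer circle. The packing is \emph{integral} if all curvatures are integers, and \emph{primitive} if they have no common factor. See \cite{KN,FSZ} for many examples.

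Put $N(T):=\#\{C\in\cP:|b(C)|\le T\}$. Let $N_j^\flat(T)$ be the number of sets of $j$ mutually tangent circles in $\cP$, all of whose curvatures are squarefree and at most $T$ in absolute value. Thus $N_1^\flat$ counts circles. For an integer $\Delta$ and a prime $p\nmid2\Delta$, set
\[
n_p(\Delta):=\begin{cases}(p+1)^2&\text{if $\Delta$ is a square modulo $p$,}\\ p^2+1&\text{otherwise.}\end{cases}
\]
All implied constants may depend on the packing.

\begin{theorem}[Main Theorem]\label{main}
Let $\cP$ be a bounded integral Kleinian packing.
\begin{enumerate}
\item Suppose that $\cP$ is Apollonian and primitive. There is an $\eta>0$ such that for $1\le j\le4$,
\begin{equation}\label{main1}
N_j^\flat(T)=\mathfrak S_j\,N(T)+O(T^{\gd-\eta}),
\end{equation}
where
\[
\mathfrak S_j=\binom3{j-1}\,\kappa_j\prod_{p>2}\left(1-\frac{j(p+1)-\binom j2}{p\,n_p(-1)}\right).
\]
The even curvatures of $\cP$ all lie in one class modulo $4$. If this class is $2$ then $\kappa_j=1$, and if it is $0$ then $(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(\frac12,\frac16,0,0)$.
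\item Suppose only that $\gd>6/5$. There are integers $\Delta<0$ and $\B\ge1$, with $2\Delta\mid\B$, such that
\begin{equation}\label{main2}
\lim_{T\to\infty}\frac{N_1^\flat(T)}{N(T)}=\kappa\prod_{p\nmid\B}\left(1-\frac{p+1}{p\,n_p(\Delta)}\right).
\end{equation}
Here $\kappa$ is the density of the circles $C$ with $p^2\nmid b(C)$ for all $p\mid\B$. It is positive as soon as there is one such circle.
\end{enumerate}
\end{theorem}

\begin{corollary}
Order the circles of a packing by curvature.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item In the Apollonian packing $(-1,2,2,3)$, the circles of squarefree curvature have density
\[
\prod_{p\equiv1(4)}\left(1-\frac1{p(p+1)}\right)\prod_{p\equiv3(4)}\left(1-\frac{p+1}{p(p^2+1)}\right)\approx0.794.
\]
In the packing $(-11,21,24,28)$ the density is half of this.
\item If a bounded integral Kleinian packing with $\gd>6/5$ has one circle of squarefree curvature, then such circles have positive density.
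\end{enumerate}
\end{corollary}

\begin{remark}
The closest earlier work known to us is that of Bourgain and Kontorovich \cite{BK17}, who find squarefree discriminants in thin semigroups of continued fractions. Their result is a lower bound, for semigroups of nearly full dimension. They remove large square factors by bounding multiplicities in the ambient lattice. In an Apollonian packing the analogous bound for the multiplicity of a curvature is $T^{1+\vep}$. It removes only the primes $p>T^{2-\gd+\vep}$, and this range is empty because $\gd<3/2$. Nor would a better spectral gap suffice by itself: the orbit modulo $p^2$ has about $p^6$ points, so $T^\gd$ quadruples cannot equidistribute in it once $p$ is much larger than $T^{\gd/6}$.
\end{remark}

\begin{remark}
Without multiplicity, almost every admissible integer is a curvature of a given primitive Apollonian packing \cite{BK14}, and hence so is almost every admissible squarefree integer. This gives no lower density for the circles, whose number is $T^\gd$ rather than $T$. Local predictions can also fail: by \cite{HKRS}, certain admissible families $\{un^2\}$ are missed entirely. Theorem \ref{main} shows that no such effect alters the squarefree density.
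\end{remark}

\begin{remark}
The idea of factoring a thin orbit to create a bilinear structure is taken from Bourgain and Kontorovich \cite{BK14,BK17}. We estimate the resulting sums by the double counting of K\H ov\'ari, S\'os and Tur\'an \cite{KST}. For small primes we smooth the count and apply the spectral gap uniformly in the level, as in \cite{Kon,KO}.
\end{remark}

\begin{remark}
We do not know how to treat packings with $\gd\le6/5$, if any exist. Our method does not break the parity barrier, and the conjectures of \cite{FS} on prime curvatures remain open.
\end{remark}

Section \ref{back} recalls the facts we need on circle packings and their symmetry groups. The Main Estimate, which covers the second and third ranges above, is proved in \S\ref{est}. Section \ref{prelim} treats small moduli in Apollonian packings, and \S\ref{finish} carries out the sieve. Two algebraic lemmas are proved in the Appendices.

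\section{Background Material}\label{back}

From now on $\cP$ is a bounded integral Kleinian packing with group $\G$, and $\gd>1$.

\subsection{The lattice of circles and Strong Approximation}

Let $V=\R\times\R\times\R^2$ carry the bilinear form $\ip\cdot\cdot$ of signature $(3,1)$ whose quadratic form is $(\hat b,b,w)\mapsto|w|^2-\hat bb$. A circle of curvature $b$ and center $z$ has the inversive coordinates
\[
x=(b|z|^2-1/b,\ b,\ bz),\qquad\ip xx=1;
\]
see \cite{LMW}. M\"obius transformations act linearly in these coordinates, so we regard $\G$ as a subgroup of $G=\SO^\circ(V)$. We identify $\cP$ with the $\G$-invariant set $\cX\subset V$ of its coordinate vectors. Then
\begin{equation}\label{bx}
b(x)=\ip xv,\qquad v:=(-2,0,0,0),\qquad\ip vv=0.
\end{equation}
The vector $v$ represents $\infty\notin\Lambda$, so its stabilizer in $\G$ is finite. Since the packing is bounded, the Euclidean norm satisfies
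\begin{equation}\label{xb}
|x|\asymp|b(x)|\qquad(x\in\cX).
\end{equation}
Distinct $x,x'\in\cX$ have $\ip x{x'}\le-1$, with equality exactly when they are tangent. At most two circles pass through any point, and the tangency graph is planar. Hence
\begin{equation}\label{planar}
\text{any $n$ circles of $\cP$ contain at most $3n$ tangent pairs.}
\end{equation}

As $\gd>1$, the limit set is not contained in a circle, so $\G$ is Zariski dense in $G$. The next lemma is standard; a proof is in Appendix \ref{appA}.

\begin{lemma}\label{lattice}
There is a $\G$-invariant lattice $L\subset V$ containing $\cX$ and $v$, and an integer $\ell\ge1$, such that $\ell\ip\cdot\cdot$ is integer valued on $L$.
\end{lemma}

Let $\Delta<0$ be the determinant of $\ell\ip\cdot\cdot$ on $L$, and write $L_p=L\otimes\Z_p$. Choose a positive multiple $\B$ of $2\Delta$ which is divisible by every prime $p$ with $v\in pL$. For $p\nmid\B$, the lattice $L_p$ is unimodular and the vectors of $\G v$ are primitive in it.

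\begin{theorem}[Strong Approximation \cite{MVW,Nori}]\label{SA}
After enlarging $\B$, the closure of $\G$ in $\prod_p\SO(L_p)$ contains the image of $\prod_{p\nmid\B}\operatorname{Spin}(L_p)$.
\end{theorem}

By an \emph{isotropic line modulo $p^2$} we mean a primitive zero of the form in $L/p^2L$, up to units. For $p\nmid\B$, the spin group permutes these lines transitively. They are the points of a smooth quadric surface having $n_p(\Delta)$ points modulo $p$, so there are $p^2n_p(\Delta)$ of them. Those orthogonal to a given $x\in\cX$ form a smooth conic, since $\ip xx=1$, and number $p(p+1)$. Their proportion is therefore
\begin{equation}\label{conic}
\frac{p+1}{p\,n_p(\Delta)}.
\end{equation}

\subsection{Geometry and counting in infinite volume}\label{geom}

Realize $\HH^3$ as one sheet of $\{u\in V:\ip uu=-1\}$, and fix a point $o$ in the convex hull of $\Lambda$. Each $x\in\cX$ bounds a hyperbolic plane $\Pi_x=x^\perp\cap\HH^3$, which lies in this hull. Put $r(x)=d(o,\Pi_x)$. Then $\sinh r(x)=|\ip xo|$, and
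\begin{equation}\label{norms}
|x|\asymp e^{r(x)},\qquad\|g\|\asymp\|g^{-1}\|\asymp e^{d(o,go)}\quad(g\in G).
\end{equation}

\begin{theorem}[{Oh--Shah \cite[Theorem 1.4]{OS}}]\label{OhShah}
Let $\G_0$ be a normal subgroup of finite index in $\G$, and let $x_0\in\cX$. Then
\[
\#\{x\in\G_0x_0:|b(x)|\le T\}\sim c\,T^\gd,
\]
where $c>0$ depends only on $\G_0$ and on the orbit $\G x_0$.
\end{theorem}

Indeed, the constant in \cite{OS} depends on $x_0$ only through the skinning size of $\G_0x_0$. This is computed from the Patterson--Sullivan density of $\G_0$, which is that of $\G$. It is therefore unchanged when $x_0$ is moved by an element of $\G$.

By Theorem \ref{OhShah}, \eqref{xb} and Sullivan's work \cite{Sul79,Sul84}, we have for all $X>0$
\begin{equation}\label{counts}
\#\{x\in\cX:|x|\le X\}\ll X^\gd,\qquad\#\{\g\in\G:\|\g\|\le X\}\ll X^\gd.
\end{equation}

Since $\G$ is geometrically finite, it has finitely many orbits of parabolic points, and there is a $\G$-invariant family of disjoint open horoballs based at them. These may be shrunk at will, and $\G$ acts cocompactly on the part of the convex hull which lies outside them \cite{Bow}. We choose the horoballs so that none contains $o$, and so that
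\begin{equation}\label{shrink}
\text{$\Pi_x$ meets a horoball only if $x$ passes through its base point.}
\end{equation}
To see that this is possible, conjugate so that the base point is $\infty$ and $\G$ contains $z\mapsto z+\omega$. A circle of $\cP$ which misses this point bounds a Euclidean disc disjoint from its translate. Its radius is thus at most $|\omega|/2$, and its plane stays below the height $|\omega|$.

Fix $K$ such that every point of the hull outside the horoballs is within distance $K$ of $\G o$.

\subsection{The Apollonian group and its spectral gap}\label{apol}

In this subsection $\cP$ is Apollonian and primitive. We refer to \cite{GLMWY} and \cite[\S2]{KO} for the following description. The curvatures of four mutually tangent circles form a zero of the Descartes form
\[
F(y)=2(y_1^2+y_2^2+y_3^2+y_4^2)-(y_1+y_2+y_3+y_4)^2.
\]
Let $S_i$ replace $y_i$ by $2\sum_{k\ne i}y_k-y_i$ and fix the other entries. The Apollonian group $\cA$ is the free product of the four involutions $S_i$. Let $v_0$ be the root quadruple of $\cP$.

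Every circle outside the root is inscribed between three earlier ones, its \emph{parents}. Of two tangent circles not both in the root, one is a parent of the other. The circles outside the root correspond bijectively to the nonempty reduced words $\g=S_i\cdots$ in $\cA$. The $i$-th entry of $\g v_0$ is the curvature $b_0$ of the circle, and the other entries are the curvatures $b_1,b_2,b_3$ of its parents. The curvatures of two tangent circles have positive sum, and
\begin{equation}\label{gap}
b_0\ge b_1+b_2+b_3.
\end{equation}
For words of length one, \eqref{gap} follows from the definition of the root, and in general it follows by induction. In particular $b_0$ is strictly the largest entry.

Let $\G_\cA$ consist of the elements of determinant one in the group generated by $\cA$ and the permutation matrices. Permutations normalize $\cA$, and $\cA$ is trivial modulo $2$. So each element of $\G_\cA$ is uniquely a permutation times an element of $\cA$. We view $\G_\cA$ as a discrete subgroup of $\SO^\circ_F(\R)\cong G$. If the rows of the invertible matrix $W$ are the inversive coordinates of the root circles, then the rows of $\g W$ are those of the circles with curvatures $\g v_0$ \cite{LMW}. Hence \eqref{xb} gives
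\begin{equation}\label{gv}
\|\g\|\asymp|\g v_0|\qquad(\g\in\G_\cA).
\end{equation}

\begin{theorem}[{Fuchs \cite{Fuchs}; see also \cite[Theorem 1.4]{FS}}]\label{fuchs}
Let $d$ be odd and squarefree. The reduction of $\cA v_0$ modulo $d^2$ is the product of its reductions modulo $p^2$ for $p\mid d$. For $p\ge5$ the reduction modulo $p^2$ consists of all primitive zeros of $F$. The reduction modulo $9$ consists of all zeros of $F$ lying above the reduction modulo $3$.
\end{theorem}

Let $\G_\cA(q)$ be the kernel of reduction modulo $q$. The group $G$ acts on $L^2(\G_\cA(q)\bk G)$ by $(g.\Psi)(h)=\Psi(hg)$. Call $\Psi$ \emph{new} if its average over left translations by $\G_\cA/\G_\cA(q)$ vanishes. Let $\mathcal S$ denote the $L^2$ Sobolev norm of order two.

\begin{theorem}[{Varj\'u \cite[Appendix]{BK14}, with \cite[Proposition 5.3]{KO}}]\label{mix}
There is a $\theta\in(1,\gd)$ such that, uniformly in $q\ge1$,
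\[
|(g.\Psi_1,\Psi_2)_{L^2}|\ll\|g\|^{\theta-2}\,\mathcal S(\Psi_1)\,\mathcal S(\Psi_2)
\]
for all $\Psi_1,\Psi_2\in C_c^\infty(\G_\cA(q)\bk G)$ with $\Psi_1$ new.
\end{theorem}

To match the statements in \cite[\S\S4.2--4.3]{BK14}, note that Varj\'u's uniform gap between the first two eigenvalues concerns the congruence subgroups of the spin cover of $\cA\cap G$. The image of one of these has finite index in $\G_\cA(q)$, which therefore inherits the gap. The base eigenfunction is $\G_\cA$-invariant, and all non-spherical irreducible unitary representations of $G$ are tempered. So the complementary series occurring in the new space have parameters bounded away from $\gd$, and the stated decay follows.

\section{The Main Estimate}\label{est}

Suppose that a circle is written as $x=\gb x'$, with $\gb\in\G$ and $x'\in\cX$. By \eqref{bx},
\[
b(x)=\ip{x'}y,\qquad y=\gb^{-1}v.
\]
So the condition $p^2\mid b(x)$ says that the point $y$ lies on the circle $x'$ modulo $p^2$. Two circles ought to meet in at most two points. If they do, then among $A$ circles and $B$ points the proportion of incident pairs is $O(A^{-1}+B^{-1/2})$. This is far from the expected $p^{-2}$, but to sum over primes we only need to save a little more than $p$. We can do this once $A>p^{1+\vep}$ and $B>p^{2+\vep}$, and since $AB$ may be as large as $T^\gd$, we reach $p<T^{\gd/3-\vep}$. The same double counting over $\Z$ treats the largest primes. The outcome is as follows.

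\begin{theorem}[Main Estimate]\label{ME}
Let $\cP$ be a bounded integral Kleinian packing with $\gd>1$, and let $T\ge1$.
\begin{enumerate}
\item For any set $S$ of integers in $[-T,T]$ and any $\vep>0$,
\[
\#\{C\in\cP:b(C)\in S\}\ll_\vep T^{\gd+\vep}\left(\frac{|S|}{T^{\gd/2}}\right)^{(\gd-1)/4}.
\]
\item If $\gd>6/5$, there is a $c>0$ such that for all $P\ge1$,
\[
\#\{C\in\cP:|b(C)|\le T,\ p^2\mid b(C)\text{ for some prime }p>P\}\ll T^\gd P^{-c}.
\]
\end{enumerate}
\end{theorem}

The rest of this section is devoted to the proof. We first show that most circles can be factored at a prescribed scale, the only obstacle being a long excursion into a cusp. Let $\sigma_x:[0,r(x)]\to\HH^3$ be the unit speed geodesic from $o$ to the nearest point of $\Pi_x$. It lies in the convex hull of $\Lambda$.

\begin{definition}
An element $\gb\in\G$ is a {\bf cut} of $x$ at time $t\in[0,r(x)]$ if $d(\sigma_x(t),\gb o)\le K$. It is a {\bf $(U,Z)$-cut} if this holds for some $t$ with $U\le e^t\le UZ$.
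\end{definition}

If $\gb,\gb'$ are cuts of $x$ at times $t\le t'$, then \eqref{norms} and the triangle inequality give
\begin{equation}\label{cut}
\|\gb\|\ll e^t,\qquad\|\gb^{-1}\gb'\|\ll e^{t'-t},\qquad|\gb'^{-1}x|\ll|x|e^{-t'}.
\end{equation}

\begin{proposition}\label{cutting}
For $T,U,Z\ge1$, the number of $x\in\cX$ with $|b(x)|\le T$ which have no $(U,Z)$-cut is
\[
\ll T^\gd Z^{1-\gd}+(UZ)^\gd.
\]
\end{proposition}

\begin{proof}
By \eqref{counts}, there are $O((UZ)^\gd)$ circles with $e^{r(x)}<UZ$. For any other circle without a $(U,Z)$-cut, the segment $\sigma_x([\log U,\log UZ])$ is covered by the horoballs. Being connected, it lies in a single horoball $H$. The geodesic enters $H$ at a time $t\le\log U$. The entry point lies in no horoball, so there is a cut $\gb$ at time $t$. Then $\gb^{-1}H$ belongs to the finite set $\mathcal H$ of horoballs within distance $K$ of $o$.

Suppose that $\sigma_x$ ends inside $H$. By \eqref{shrink}, $x$ is one of at most two circles through the base point of $H$. As $\|\gb\|\ll U$, there are $O(U^\gd)$ such circles.

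Otherwise $\sigma_x$ leaves $H$ at a time $t'\ge\log UZ$, where it has a cut $\gb'$. The element $h=\gb^{-1}\gb'$ maps $\gb'^{-1}H\in\mathcal H$ to $\gb^{-1}H\in\mathcal H$. So it lies in one of finitely many cosets of stabilizers of horoballs in $\mathcal H$. Each stabilizer is, up to conjugacy and finite index, a discrete group of translations $z\mapsto z+\omega$, and such a translation has norm $\asymp1+|\omega|^2$ in $G$. Hence there are $O(X)$ possible $h$ with $\|h\|\le X$.

Now $x=\gb hx'$ with $x'=\gb'^{-1}x\in\cX$. Let $i$ and $k$ be the integer parts of $t$ and $t'$. By \eqref{cut} and \eqref{counts}, the number of triples $(\gb,h,x')$ is
\[
\ll\sum_{0\le i\le\log U}\ \sum_{k\ge\log UZ-1}e^{\gd i}\cdot e^{k-i}\cdot(Te^{-k})^\gd
=T^\gd\sum_{i,k}e^{-(\gd-1)(k-i)}\ll T^\gd Z^{1-\gd}.\qedhere
\]
\end{proof}

Call two circles of $\cP$ \emph{separated} if they are distinct and not tangent, that is, if $\ip x{x'}<-1$. By planarity, the double counting only needs information about separated pairs.

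\begin{lemma}\label{KST}
Let $\cX_0\subset\cX$ and $\cY$ be finite sets, and let $I\subset\cX_0\times\cY$. Suppose that for any separated $x,x'\in\cX_0$ there are at most $M$ elements $y$ with $(x,y),(x',y)\in I$. Then
\[
|I|\le7|\cY|+|\cX_0|\,(M|\cY|)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\nu(y)$ be the number of $x$ with $(x,y)\in I$. By \eqref{planar}, at most $7\nu(y)$ ordered pairs of these $x$ are equal or tangent. Thus $\sum_y\nu(y)^2\le7|I|+M|\cX_0|^2$. Cauchy--Schwarz gives $|I|^2\le|\cY|(7|I|+M|\cX_0|^2)$, and the claim follows.
\end{proof}

The next two lemmas supply the bound $M$. The last step of the first one uses a familiar feature of quadrics, that a congruence between points forces a congruence to the square of the modulus; compare \cite{SX}.

\begin{lemma}\label{modp}
Let $p\nmid\B$, and let $x,x'\in\cX$ be separated, with $\ell(|\ip x{x'}|+1)<p^2$. Let $\cY\subset\G v$ satisfy $\ell|\ip y{y'}|<p^4$ for all $y,y'\in\cY$. Then at most two $y\in\cY$ satisfy
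\begin{equation}\label{both}
\ip xy\equiv\ip{x'}y\equiv0\pmod{p^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $k=\ip x{x'}$. The integers $\ell(k\pm1)$ are nonzero, are less than $p^2$ in absolute value, and differ by $2\ell$, which is prime to $p$. (Note that $\ell\mid\B$ may be assumed, by enlarging $\B$.) So the Gram determinant $1-k^2$ of $x,x'$ has $p$-adic valuation at most one. In particular $x,x'$ are independent modulo $p$.

Since $L_p$ is unimodular, the map $y\mapsto(\ip xy,\ip{x'}y)$ sends $L_p$ onto $\Z_p^2$, and the determinant of its kernel $E$ has the same valuation as $1-k^2$. In a suitable basis the form on $E$ is $u_1s_1^2+u_2s_2^2$, with $u_1$ a unit and $p^2\nmid u_2$.

A solution $y\in\cY$ of \eqref{both} is congruent modulo $p^2$ to a primitive vector of $E$ with $u_1s_1^2+u_2s_2^2\equiv0\pmod{p^2}$. If $p\mid u_2$, this congruence forces $p\mid s_1$ and then $p\mid s_2$, so there is no solution. If $p\nmid u_2$, then $s_2$ is a unit and $s_1/s_2$ takes at most two values modulo $p^2$. Hence the solutions lie on at most two isotropic lines modulo $p^2$.

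Suppose that $y,y'\in\cY$ lie on the same line, say $y'-ty\in p^2L$ with $t\in\Z$ prime to $p$. Both vectors are isotropic, so $p^4$ divides
\[
\ell\ip{y'-ty}{y'-ty}=-2t\,\ell\ip y{y'}.
\]
By hypothesis this forces $\ip y{y'}=0$. Orthogonal isotropic vectors in signature $(3,1)$ are proportional. As $\G$ preserves $L$ and each half of the light cone, we get $y=y'$.
\end{proof}

\begin{lemma}\label{divisor}
Let $x,x'\in\cX$ be separated, with $|x|,|x'|\ll T$, and let $n,n'$ be integers in $[-T,T]$. The number of isotropic $y\in L$ with $\ip xy=n$ and $\ip{x'}y=n'$ is $O_\vep(T^\vep)$.
\end{lemma}

\begin{proof}
Write $[\cdot,\cdot]=\ell\ip\cdot\cdot$, and let $D=[x,x']^2-\ell^2$, a positive integer. The span of $x,x'$ has signature $(1,1)$, so $E=L\cap\{x,x'\}^\perp$ is a positive definite lattice of rank two. The orthogonal projection $y_0$ of $y$ to this span is determined by $n$ and $n'$, and $Dy_0\in\Z x+\Z x'$ by Cramer's rule. Hence $y$ is determined by the vector $z=D(y-y_0)\in E$, which satisfies
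\[
[z,z]=m:=-D^2[y_0,y_0]\ll T^{O(1)}.
\]
If $m=0$ then $z=0$. Otherwise fix one solution $z_0$ and a basis of $E$. Let $e\ge1$ be the determinant of $[\cdot,\cdot]$ on $E$, and let $h\in\Z$ be the determinant of $(z_0,z)$ in this basis. The pair $([z,z_0],h)$ determines $z$, and the Gram determinant of $z_0,z$ gives
\[
[z,z_0]^2+eh^2=m^2.
\]
So $[z,z_0]+h\sqrt{-e}$ is an algebraic integer of norm $m^2$ in an imaginary quadratic field. The number of these is at most six times the number of divisors of $m^2$.
\end{proof}

\begin{proof}[Proof of the Main Estimate, part (1)]
Put $\rho=|S|T^{-\gd/2}$. We may assume that $S$ is nonempty and that $\rho\le1$. Let $Z=\rho^{-1/4}$, so that $1\le Z\le T^{1/4}$. By Proposition \ref{cutting}, all but $O(T^\gd Z^{1-\gd})$ of the circles with $|b(x)|\le T$ have a $(T/Z^2,Z)$-cut $\gb$. For these, \eqref{cut} gives
\[
x=\gb x',\qquad\|\gb\|\ll T/Z,\qquad|x'|\ll Z^2.
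\]
Let $\cX_0$ be the set of $x'\in\cX$ in this range, and let $\cY$ be the set of $y=\gb^{-1}v$ with $\gb$ in this range. The pair $(x',y)$ determines $x$ up to $O(1)$ choices, and $b(x)=\ip{x'}y$.

Apply Lemma \ref{KST} to the pairs with $\ip{x'}y\in S$. By Lemma \ref{divisor}, we may take $M\ll|S|^2T^\vep$. The number of circles with curvature in $S$ is therefore
\[
\ll T^\gd Z^{1-\gd}+(T/Z)^\gd+Z^{2\gd}(T/Z)^{\gd/2}|S|T^\vep
\ll T^{\gd+\vep}\left(Z^{1-\gd}+\rho Z^{3\gd/2}\right).
\]
Here $Z^{1-\gd}=\rho^{(\gd-1)/4}$. Since $\gd\le2$, we also have $\rho Z^{3\gd/2}\le\rho^{1/4}\le\rho^{(\gd-1)/4}$.
\end{proof}

\begin{proof}[Proof of the Main Estimate, part (2)]
Since $\gd>6/5$, we can fix $a$ and $\tau$ with
\[
\frac1\gd<a<1,\qquad1-\frac\gd2<\tau<\frac1{3a}.
\]
We may assume that $P$ exceeds a large constant, and that $P\le T^{1/2}$.

The nonzero integers in $[-T,T]$ divisible by the square of a prime $p>T^\tau$ number $O(T^{1-\tau})$. As $1-\tau<\gd/2$, part (1) bounds their contribution by $O(T^{\gd-c_1})$ for some $c_1>0$. This is $O(T^\gd P^{-2c_1})$.

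It remains to treat dyadic ranges $Q<p\le2Q$ with $P\le Q\le T^\tau$. Set
\[
X=Q^a,\qquad Y=Q^{2a},\qquad Z=Q^{(a\gd-1)/(4\gd)}.
\]
Then $XY\le T$ and $1\le Z^2\le X$. By Proposition \ref{cutting}, all but $O(T^\gd Z^{1-\gd})$ of the circles with $|b(x)|\le T$ have both a $(Y/Z,Z)$-cut $\gb$ and a $(T/X,Z)$-cut $\gb'$. Put $\g=\gb^{-1}\gb'$ and $x'=\gb'^{-1}x$. By \eqref{cut},
\begin{equation}\label{three}
x=\gb\g x',\qquad\|\gb\|\ll Y,\qquad\|\g\|\ll\frac{TZ^2}{XY},\qquad|x'|\ll X,
\end{equation}
and $b(x)=\ip{\g x'}{\gb^{-1}v}$.

Fix $p$ and the middle factor $\g$. Let $\cX_0$ be the set of all $\g x'$, and $\cY$ the set of all $\gb^{-1}v$, with $x'$ and $\gb$ in the ranges \eqref{three}. Because $\g$ preserves the form, inner products within $\cX_0$ are $O(Q^{2a})$, however large $\g$ may be. Those within $\cY$ are $O(Q^{4a})$. Since $a<1$ and $Q$ is large, Lemma \ref{modp} applies. Lemma \ref{KST} with $M=2$ then bounds the number of pairs $(\gb,x')$ with $p^2\mid b(x)$ by
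\[
O(Y^\gd+X^\gd Y^{\gd/2})=O\left((XY)^\gd Q^{-a\gd}\right).
\]
Summing over $\g$ and $p$, we find that the dyadic range contributes
\[
\ll T^\gd Z^{1-\gd}+T^\gd Z^{2\gd}Q^{1-a\gd}
=T^\gd\left(Z^{1-\gd}+Q^{-(a\gd-1)/2}\right)\ll T^\gd Q^{-c_2}
\]
for some $c_2>0$. The sum over $Q=P,2P,4P,\dots$ is $O(T^\gd P^{-c_2})$, and the Main Estimate is proved.
\end{proof}

\section{Preliminaries for the Sieve}\label{prelim}

In this section $\cP$ is Apollonian and primitive, and the notation is that of \S\ref{apol}. Define
\[
\Omega_T:=\{y\in\R^4:\max(y_1,y_2,y_3)<y_4\le T\},\qquad\cG_T:=\{\g\in\G_\cA:\g v_0\in\Omega_T\}.
\]
Each circle outside the root with curvature at most $T$ corresponds to exactly three elements of $\cG_T$. They are obtained from its reduced word by the permutations of the correct sign which put the largest entry last. Only $O(1)$ elements of $\cG_T$ do not arise in this way, so $|\cG_T|=3N(T)+O(1)$.

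\subsection{Sums over congruence classes}

We first bound the number of quadruples whose two largest entries are close.

\begin{lemma}\label{chain}
Let $1\le M\le T$. The number of circles of curvature at most $T$ having two parents whose curvatures sum to at most $M$ is $O(T^{1/2}M^{\gd-1/2})$.
\end{lemma}

\begin{proof}
Consider the tangent pairs whose curvatures have sum $m\in[M',2M')$, where $M'\ge1$. Both curvatures are $O(M')$, so there are $O(M'^\gd)$ such pairs by \eqref{planar}. The circles tangent to both members of a pair form a chain whose curvatures satisfy $c_{n+1}-2c_n+c_{n-1}=2m$. At most $O((T/M')^{1/2})$ of these have curvature at most $T$. Now sum over dyadic $M'\le M$.
\end{proof}

\begin{proposition}\label{equi}
There is an $\eta_1>0$ with the following property. Let $q\ge1$, let $\phi$ be a function on $(\Z/q\Z)^4$ with $|\phi|\ll1$, and let $\bar\phi$ be its mean over the reduction of $\G_\cA v_0$. Then
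\[
\sum_{\g\in\cG_T}\phi(\g v_0)=3\bar\phi\,N(T)+O(q^8T^{\gd-\eta_1}).
\]
\end{proposition}

\begin{proof}
Subtracting the mean, we may assume that $\bar\phi=0$. Let $\xi=T^{-(\gd-\theta)/11}$, with $T$ large. Let $\psi\ge0$ be a smooth function of integral one on $G$, supported in the $\xi$-neighborhood $\mathcal U$ of the identity, with $\mathcal S(\psi)\ll\xi^{-5}$. Put
\[
\Psi_1(g)=\sum_{\g\in\G_\cA}\phi(\g v_0)\psi(\g^{-1}g),\qquad\Psi_2(g)=\sum_{\g\in\G_\cA(q)}\psi(\g^{-1}g).
\]
Both are functions on $\G_\cA(q)\bk G$, and $\Psi_1$ is new because $\bar\phi=0$. The sets $\g\,\mathcal U$ are disjoint, and $\G_\cA(q)$ has index at most $q^{16}$. Hence $\mathcal S(\Psi_1)\mathcal S(\Psi_2)\ll q^8\xi^{-10}$.

Let $f$ be the indicator function of $\{g\in G:gv_0\in\Omega_T,\ \|g\|\le AT\}$, where $A$ is a large constant. By \eqref{gv}, the restriction of $f$ to $\G_\cA$ is the indicator function of $\cG_T$. Unfolding gives
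\begin{equation}\label{unfold}
\int_Gf(g)(g.\Psi_1,\Psi_2)_{L^2}\,dg=\sum_{\g\in\G_\cA}\phi(\g v_0)\tilde f(\g),
\end{equation}
where $\tilde f(\g)=\iint f(h^{-1}\g h')\psi(h)\psi(h')\,dh\,dh'$. The set $\{\|g\|\le X\}$ has volume $O(X^2)$. So by Theorem \ref{mix}, the left side of \eqref{unfold} is $O(q^8\xi^{-10}T^\theta)$.

It remains to count the $\g$ with $\tilde f(\g)\ne f(\g)$. These have $\|\g\|\ll T$, and so
\[
|h^{-1}\g h'v_0-\g v_0|\ll\xi\|\g\|\ll\xi T\qquad(h,h'\in\mathcal U).
\]
If $\g v_0\in\Omega_T$, then the norm condition in $f$ holds for all the elements $h^{-1}\g h'$, by the choice of $A$. It follows that $\g v_0$ lies within $O(\xi T)$ of the boundary of $\Omega_T$. Thus either its largest entry is $T+O(\xi T)$, or its two largest entries differ by $O(\xi T)$. By \eqref{NT}, the first case occurs $O(\xi T^\gd+T^{\gd-\eta_0})$ times. In the second case, \eqref{gap} shows that the other two entries have sum $O(\xi T)$. By Lemma \ref{chain}, this occurs $O(\xi^{\gd-1/2}T^\gd)$ times.

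Since $\xi^{-10}T^\theta=\xi T^\gd$, every error term saves a fixed power of $T$.
\end{proof}

\subsection{Sums over square divisors}

Fix $1\le j\le4$, and let $J$ range over the $\binom3{j-1}$ subsets of $\{1,2,3,4\}$ which have size $j$ and contain $4$. For $d$ odd and squarefree, let $\Phi_d(y)$ be the number of $J$ such that
\begin{itemize}
\item $4\nmid y_i$ for all $i\in J$, and
\item for each prime $p\mid d$ there is an $i\in J$ with $p^2\mid y_i$.
\end{itemize}
This is a function modulo $4d^2$. Its mean is computed in Appendix \ref{appB}.

\begin{lemma}\label{local}
The even curvatures of $\cP$ all lie in one class modulo $4$. With $\kappa_j$ as in the Main Theorem,
\[
\bar\Phi_d=\binom3{j-1}\kappa_j\prod_{p\mid d}\frac{j(p+1)-\binom j2}{p\,n_p(-1)}\ll_\vep d^{-2+\vep}.
\]
\end{lemma}

Proposition \ref{equi} now gives
\begin{equation}\label{Phid}
\sum_{\g\in\cG_T}\Phi_d(\g v_0)=3\bar\Phi_d\,N(T)+O(d^{16}T^{\gd-\eta_1}).
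\end{equation}
We also need the Main Estimate for all four entries of a quadruple.

\begin{lemma}\label{parents}
For $D\ge1$, the number of $\g\in\cG_T$ such that some entry of $\g v_0$ is divisible by the square of a prime $p>D$ is $O(T^\gd D^{-c})$.
\end{lemma}

\begin{proof}
Let $C$ have curvature $b$, with $|b|\le T$. A circle having $C$ as a parent has curvature greater than $|b|$. For $B\ge|b|$, those with curvature in $[B,2B]$ bound disjoint discs of area $\gg B^{-2}$ inside an annulus of area $O(1/(|b|B))$. There are thus $O(B/|b|)$ of them, and $C$ belongs to the quadruples of $O(T/|b|)$ elements of $\cG_T$. By Theorem \ref{ME}(2), the number in question is
\[
\ll\sum_{2^k\le T}\frac T{2^k}\cdot2^{k\gd}D^{-c}\ll T^\gd D^{-c}.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{finish}

\subsection{Part (1)}

A set of $j$ mutually tangent circles which is not contained in the root consists of one circle together with $j-1$ of its parents. By M\"obius inversion,
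\begin{equation}\label{mobius}
3N_j^\flat(T)=\sum_{\g\in\cG_T}\ \sum_d\mu(d)\Phi_d(\g v_0)+O(1),
\end{equation}
where $d$ runs over the odd squarefree positive integers. Let $D=T^{\eta_1/35}$. By \eqref{Phid} and Lemma \ref{local}, the terms with $d\le D$ contribute
\[
3N(T)\sum_{d\le D}\mu(d)\bar\Phi_d+O(D^{17}T^{\gd-\eta_1})=3\mathfrak S_jN(T)+O(T^{\gd+\vep}/D).
\]

The entries of $\g v_0$ are nonzero and $O(T)$, so for each $\g$ only $O(T^\vep)$ values of $d$ contribute to \eqref{mobius}. Suppose that some $d>D$ does. If $d$ has a prime factor greater than $D$, then $\g$ is counted by Lemma \ref{parents}. If not, $d$ has a divisor $d'\in(D,D^2]$, and $\Phi_{d'}(\g v_0)\ge1$. By \eqref{Phid}, the number of $\g$ of this second kind is
\[
\ll\sum_{D<d'\le D^2}\left(T^\gd d'^{-2+\vep}+d'^{16}T^{\gd-\eta_1}\right)\ll T^{\gd+\vep}/D.
\]
So the terms with $d>D$ contribute $O(T^{\gd+2\vep}(D^{-c}+D^{-1}))$. Taking $\vep$ small gives \eqref{main1}.

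\subsection{Part (2)}

Take $\Delta$ and $\B$ as in \S\ref{back}. Fix $z\ge\B$, let $q=\prod_{p\le z}p^2$, and let $\G(q)$ be the kernel of the action of $\G$ on $L/qL$. The residue of $b(x)$ modulo $q$ is constant on each $\G(q)$-orbit, once we replace $\G(q)$ by the smaller normal subgroup $\G_0=\G(\ell q)$ to clear the denominator of the form.

By Theorem \ref{OhShah}, the $\G_0$-orbits inside a given orbit $\G x_0\subset\cX$ all have the same positive density. Hence the limiting distribution of $b(x)$ modulo $q$ on $\G x_0$ is the distribution of
\[
\ip{\g x_0}v=\ip{x_0}{\g^{-1}v}
\]
for $\g$ uniform in $\G/\G_0$. In particular the density $\kappa$ exists, and it is positive if one circle satisfies the conditions at the primes dividing $\B$.

By Theorem \ref{SA}, the isotropic lines spanned by $\g^{-1}v$ modulo $p^2$, for $p\le z$ with $p\nmid\B$, are uniformly distributed. They are independent of each other and of the components of $\g$ at the primes dividing $\B$. Using \eqref{conic} and summing over the finitely many $\G$-orbits, we see that the circles with $p^2\nmid b(C)$ for all $p\le z$ have density
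\[
\kappa\prod_{\substack{p\le z\\ p\nmid\B}}\left(1-\frac{p+1}{p\,n_p(\Delta)}\right).
\]
By Theorem \ref{ME}(2), those among them whose curvature is not squarefree have upper density $O(z^{-c})$. Letting $z\to\infty$ gives \eqref{main2}, and the Main Theorem follows. \qed

\appendix

\section{Proof of Lemma \ref{lattice}}\label{appA}

Let $L_1$ and $L_2$ be the $\Z$-spans of $\cX$ and of $\G v$. Both are $\G$-invariant, and both span $V$ because $\G$ acts irreducibly. By integrality, $\ip x{\g v}=b(\g^{-1}x)\in\Z$. So each of $L_1,L_2$ pairs integrally with a basis of $V$ chosen from the other, and both are lattices.

By Zariski density, the $\G$-invariant symmetric bilinear forms on $V$ are the multiples of $\ip\cdot\cdot$. In a basis of $L_1$, invariance is a system of linear equations with integer coefficients. Hence some nonzero multiple of $\ip\cdot\cdot$ is rational on $L_1$. Since $\ip xx=1$ for $x\in\cX$, the form itself is rational on $L_1$. The integrality of $\ip{L_1}{L_2}$ then shows that $L_2\subset L_1\otimes\Q$. We take $L=L_1+L_2$, and let $\ell$ be a common denominator for the form on $L$. In \S\ref{back} we always choose $\B$ divisible by $\ell$. \qed

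\section{Proof of Lemma \ref{local}}\label{appB}

We use the identity
\begin{equation}\label{Fid}
F(y)=(y_1-y_2)^2+(y_3-y_4)^2-2(y_1+y_2)(y_3+y_4).
\end{equation}

Let $y$ be a primitive integer zero of $F$. Since $(\sum y_i)^2=2\sum y_i^2$, the sum of its entries is even. They are not all odd, or the right side would be $8$ modulo $16$. So two entries, say $y_1,y_2$, are even and the other two are odd. Put $s=(y_1-y_2)/2$ and $t=(y_3-y_4)/2$. By \eqref{Fid},
\[
s^2+t^2=2(s+y_2)(t+y_4).
\]
Thus $s\equiv t\pmod2$. If both were odd, the left side would be $2$ and the right side $0$ modulo $4$. Hence $y_1\equiv y_2\pmod4$. Moreover, $S_i$ replaces $y_i$ by $2\sum_ky_k-3y_i\equiv y_i\pmod4$. So $\cA v_0$ is a single vector modulo $4$, which proves the first assertion.

Modulo $3$, the nonzero zeros of $F$ are the permutations of $\pm(1,1,0,0)$ and $\pm(1,1,1,0)$. The map $S_i$ replaces $y_i$ by $-\sum_ky_k$, and the ten vectors of each sign form one $\cA$-orbit. Together with Theorem \ref{fuchs}, this shows that for every odd $p$ the reduction $\cO_{p^2}$ of $\cA v_0$ modulo $p^2$ is invariant under permutations. It also contains equally many vectors on each isotropic line of $F$.

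The function $\Phi_d$ is invariant under the transposition of $y_1$ and $y_2$. Its mean over the $\G_\cA$-orbit therefore equals its mean over the orbit of the full group generated by $\cA$ and the permutations. Modulo $4d^2$ that orbit is
\[
\{\text{permutations of }v_0\bmod4\}\times\prod_{p\mid d}\cO_{p^2}.
\]
So for each $J$ the conditions at different primes are independent. The condition at $2$ has probability $1$ if the even entries are $2$ modulo $4$, and probability $\binom2j/\binom4j$ otherwise. This is $\kappa_j$.

Let $p$ be odd. The form $F$ has determinant $-16$, so it has $p^2n_p(-1)$ isotropic lines modulo $p^2$. Its restriction to $y_i=0$ has determinant $-4$, so $p(p+1)$ of these lines have $y_i\equiv0$. If $y_1\equiv y_2\equiv0\pmod{p^2}$, then by \eqref{Fid} the vector is isotropic exactly when $y_3\equiv y_4\pmod p$, which gives $p$ lines. No primitive zero has three entries divisible by $p$. By inclusion-exclusion, the probability that $p^2\mid y_i$ for some $i\in J$ is
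\[
\frac{j\,p(p+1)-\binom j2p}{p^2n_p(-1)}=\frac{j(p+1)-\binom j2}{p\,n_p(-1)}\le\frac5{p^2}.
\]
Multiplying over $p\mid d$ and summing over $J$ proves the lemma. \qed

\end{document}
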